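\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
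\newcommand{\La}{\Lambda}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fix}{Fix}

\title{Orbital integrals and affine Springer fibers of arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a simple $p$-adic group. We prove that the normalized orbital integral of an open compact subgroup $U$ over a conjugacy class $C$ is at most a constant times $\vol(U)^{\dim C/(2\dim G)}$. The constant depends on neither $C$ nor $U$, and inside hyperspecial subgroups it does not depend on $p$. Principal congruence subgroups attain the exponent. We deduce a dimension bound for Witt vector affine Springer fibers of arbitrary level, and a sharp form of the theorem of Finis--Lapid and Ab\'ert et al.\ on fixed points in congruence quotients. For $\mathrm{SL}_n(\bbZ)$ the best exponent in that theorem is $1/(n+1)$.
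\end{abstract}
\maketitle

\section{Introduction}

\subsection{General motivation}
The geometric side of the trace formula at level $U$ is built from orbital integrals of the characteristic function $1_U$, which count points on affine Springer fibers. When $U$ is hyperspecial and the conjugacy class is regular semisimple, their order of magnitude is governed by the dimension formula of Kazhdan--Lusztig and Bezrukavnikov \cite{KL,Bez}. Chi \cite{Chi} proved that formula over $p$-adic fields.

In applications to families of automorphic forms, the level is an arbitrary open compact subgroup and singular classes contribute. There is no useful classification of such subgroups, so one asks for a bound that involves only the volume of $U$. This paper gives such a bound for all conjugacy classes, with the best possible exponent.

Let $\ga$ be an element of a semisimple group $G$, or of its Lie algebra $\fg$, over a local field. The rational points of its geometric class $\ga^G$ carry a canonical invariant measure $\mu_\ga$, recalled in \S\ref{sec:measures}. For regular semisimple $\ga$ it is the stable orbital integral multiplied by $|D(\ga)|^{1/2}$, where $D$ is the Weyl discriminant. Haar measures are normalized by the Killing form. Put
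\[\ep(\ga):=\frac{\dim\ga^G}{2\dim G}.\]

\subsection{Orbital integrals for the Lie algebra}
Let $F$ be a finite extension of $\bbQ_p$, with ring of integers $\cO$ and residue field $\bbF_q$.

\begin{thm}\label{thm:Lie}
For each $d$ there are a constant $C$ and an integer $N_0\ge1$, independent of $p$ and $F$, with the following property. Let $\fg$ be a simple Lie algebra over $F$ of dimension $d$. For all $\ga,X_0\in\fg$ and every $\cO$-lattice $L\subset\fg$,
\[\mu_\ga(X_0+L)\le C\,|N_0|_F^{-1}\vol(L)^{\ep(\ga)}.\]
\end{thm}

Suppose that $G$ is absolutely almost simple over $F$, with root system $\Phi$. Let $\cG$ be any smooth affine $\cO$-model of $G$ with connected fibers, and define $w(\cG)$ by $\vol(\Lie\cG)=q^{-w(\cG)}$. In the Witt vector affine Grassmannian of $\cG$ (see \cite{Zhu}) we have the affine Springer fiber
\[X_{\cG,\ga}=\{g\in LG/L^+\cG\mid\Ad(g)^{-1}\ga\in\Lie\cG\}.\]
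As in \cite{Chi}, let $d_\fg(\ga)=\val D(\ga)$ and let $\mathrm{Art}_\ga$ be the Artin conductor of the centralizer of $\ga$.

\begin{cor}\label{cor:dim}
For every regular semisimple $\ga\in\fg$,
\[\dim X_{\cG,\ga}\le\frac{d_\fg(\ga)-\mathrm{Art}_\ga}{2}+\Bigl(1-\frac{|\Phi|}{2\dim G}\Bigr)w(\cG)+\val(N_0).\]
\end{cor}

The last term vanishes for large $p$. In that case Chi's formula shows that equality holds for every nonempty fiber of hyperspecial or principal congruence level in a split group. For other models, such as the Iwahori model, the inequality can be strict.

\subsection{Orbital integrals for the group}
We state the main theorem over $\bbQ_p$. Restriction of scalars gives it for almost simple groups over any $p$-adic field.

\begin{thm}\label{thm:group}
Let $G$ be a connected almost $\bbQ_p$-simple group and let $K\subset G(\bbQ_p)$ be an open compact subgroup. There is a constant $C$ such that
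\[\mu_\ga(\ga_0U)\le C\vol(U)^{\ep(\ga)}\]
for every $\ga\in G(\bbQ_p)$, every open subgroup $U\subset K$, and every $\ga_0\in K$ normalizing $U$. If $K$ is hyperspecial, then $C$ depends only on $\dim G$.
\end{thm}

There is no hypothesis on $p$ or on ramification. The exponent is attained as $n\to\infty$ by $U=\exp(p^n\La)$ and $\ga=\exp(p^nX)$, where $X$ is any element of a small lattice $\La\subset\fg$ closed under the bracket.

The uniformity in $p$ yields a global statement. Let $G$ be simply connected and absolutely almost simple over a number field $E$, with $G(E\otimes\bbR)$ noncompact. Let $K=\prod K_v$ be an open compact subgroup of $G(\bbA_{E,f})$ and let $\Gamma=G(E)\cap K$. The congruence subgroups of $\Gamma$ are the groups $\Delta=G(E)\cap U$ with $U\subset K$ open. Fix a lattice $\La\subset\fg(E)$ whose completions are stable under the $K_v$. For $\ga\in\Gamma$, let $t(\ga)$ be the order of the torsion subgroup of $\La/(\Ad\ga-1)\La$, and let $\Fix(\ga,\Gamma/\Delta)$ be the number of fixed points of $\ga$ on $\Gamma/\Delta$.

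\begin{thm}\label{thm:global}
For every $\eta>0$, every $\ga\in\Gamma$ and every congruence subgroup $\Delta$,
\[\frac{\Fix(\ga,\Gamma/\Delta)}{[\Gamma:\Delta]}\le C(\Gamma,\La,\eta)\;t(\ga)^{1/2}\,[\Gamma:\Delta]^{-\ep(\ga)+\eta}.\]
\end{thm}

In every Chevalley group the exponent is optimal already for one fixed element, namely a long root element (Example \ref{ex:sharp}). For instance, a given noncentral element of $\mathrm{SL}_n(\bbZ)$ fixes a proportion $O(N^{-1/(n+1)+\eta})$ of the cosets of any congruence subgroup of index $N$, and for a transvection $1/(n+1)$ cannot be increased. We do not claim that $\ep(\ga)$ is optimal for each individual $\ga$. The resulting error term in the trace formula is given in Corollary \ref{cor:trace}.

The proof starts over $\bbC$, with lattices replaced by Hermitian forms. The integral of a Gaussian over a nilpotent orbit is log-concave on the symmetric space of Hermitian forms. Among forms of given determinant it is therefore largest at an invariant one, which plays the role of a principal congruence subgroup. We then prove a general principle: an algebraic family of positive integrals that is bounded over $\bbC$ is bounded over every $p$-adic field. Harish-Chandra descent and Nori's theory carry the result from Lie algebras to groups. The method uses characteristic zero, and we prove nothing over local function fields.

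\subsection{Related works in the literature}
The Witt vector affine Springer fibers of \cite{Chi} have been studied further, at parahoric level, in \cite{BI,NV}. For fixed $U$, the boundedness of $\mu_\ga(U)$ is due to Harish-Chandra for regular semisimple $\ga$ and to Kottwitz for semisimple $\ga$ \cite[Appendix A]{ST}. Bounds for hyperspecial or parahoric level that are uniform in the field appear in \cite{ST,FHR}.

For arbitrary level, the closest results are those of Finis--Lapid \cite{FL} and of Ab\'ert et al.\ \cite[\S5]{7s}. They bound the ratio in Theorem \ref{thm:global} by a negative power of the index, without determining the exponent. The exponent that we obtain for unipotent classes was known, up to logarithms, for principal congruence subgroups \cite[\S3]{FLM}. Explicit exponents for forms of $\mathrm{PGL}_2$ are in \cite{Fr}.

Lemma \ref{lem:concave} is a form of Berndtsson's complex Pr\'ekopa theorem \cite{Ber}, proved as in \cite{CE}. Combining convexity with symmetry is a familiar device in K\"ahler geometry and K-stability \cite{BB,Zh}. Inequalities of the shape of Theorem \ref{thm:Lie} are known in real harmonic analysis as Oberlin conditions \cite{Gr}. Integrals over different local fields are compared through resolution of singularities in \cite{AA,GHS}, and toroidalization was applied to $p$-adic questions by Denef \cite{Den}.

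\subsection{Organization of the article}
In \S\ref{sec:measures} we define the measures and record a descent inequality. The complex estimate is proved in \S\ref{sec:complex} and the transfer principle in \S\ref{sec:transfer}. The Lie algebra case is completed in \S\ref{sec:Lie}, the group case in \S\ref{sec:group}, and the global results in \S\ref{sec:global}.

\subsection{Notations and conventions}
We write $|\cdot|_F$ for the modulus of a local field, so that $|z|_\bbC=|z|^2$. A nondegenerate bilinear form $b$ on an $F$-vector space defines the Haar measure $|\det b(e_i,e_j)|_F^{1/2}\,dx$, where $dx$ is the standard measure in a basis $(e_i)$. The symbol $\vol$ refers to the measures defined by the Killing form $\kappa$ of $\fg$ on its nondegenerate subspaces, and to the corresponding measures on groups and their quotients. We put $d=\dim\fg$.

A \emph{Lie lattice} is a lattice closed under the bracket. A \emph{root subalgebra} is a subalgebra $\fm\subset\fg$ that contains a Cartan subalgebra and on which $\kappa$ is nondegenerate. Such an $\fm$ is reductive. We write $M$ for the corresponding connected subgroup and $\fn$ for the orthogonal complement of $\fm$. For a lattice $L\subset\fg$ we put $L_\fm=L\cap\fm$ and $L_\fn=L\cap\fn$. Orbits of algebraic groups are geometric orbits.

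\section{Measures on conjugacy classes}\label{sec:measures}

\subsection{The canonical measures}
The tangent space of an adjoint orbit $O$ at $X$ is $\fg/\fg_X$. It carries the symplectic form $\kappa(Y,[X,Y'])$, which defines the Liouville measure $\mu_O=\mu_X$ on the rational points of $O$. The same definition applies to $M$-orbits in a root subalgebra. We have
\begin{equation}\label{eq:homog}
\mu_{tX}(tA)=|t|_F^{\dim O/2}\mu_X(A)\qquad(t\in F^\times).
\end{equation}
The tangent space of a conjugacy class at $\ga$ is $\fg/\fg_\ga$. It carries the nondegenerate bilinear form $\kappa(Y,(1-\Ad\ga)Y')$, which defines $\mu_\ga$.

\subsection{Harish-Chandra descent}
Let $G$ be adjoint over $\bbQ_p$, viewed as a subgroup of $\mathrm{GL}(\fg)$. Call $X\in\fg$ \emph{small} if all eigenvalues of $\ad X$ have valuation greater than $1/(p-1)$. Then $\exp X$ is defined, its logarithm is $X$, and the eigenvalues of $(1-e^{\ad X})/\ad X$ are units.

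\begin{lem}\label{lem:descent}
Let $s\in G(\bbQ_p)$ be a bounded semisimple element and let $\fm=\fg_s$. Let $\omega\subset\fm$ be a measurable set of small elements $X$ for which $1-s\exp X$ is invertible on $\fn$. Let $\Xi\subset G(\bbQ_p)$ be compact, and suppose that $M\cap\Xi^{-1}\Xi$ preserves $\omega$. Then for every $\ga$,
\[\mu_\ga\{gs\exp(X)g^{-1}\mid g\in\Xi,\ X\in\omega\}\le\vol(\Xi M/M)\sum_O\mu_O(\omega).\]
The sum runs over $M$-orbits $O\subset\fm$ whose number is bounded in terms of $d$, and each of them satisfies $\dim\fn+\dim O=\dim\ga^G$.
\end{lem}
\begin{proof}
We sum over the orbits of those $X\in\omega$ for which $\ga'=s\exp X$ lies in $\ga^G$. Their number is bounded, since the semisimple part of $\ga'$ is determined up to the Weyl group and there are boundedly many unipotent classes.

For such an $X$ we have $\fg/\fg_{\ga'}=\fn\oplus\fm/\fm_X$, and this sum is orthogonal for the form defining $\mu_\ga$. On the second summand, that form differs from the symplectic form by an operator with unit determinant. So under $(g,X)\mapsto gs\exp(X)g^{-1}$ the measure $\mu_\ga$ pulls back to
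\[|\det(1-\ga'\mid\fn)|^{1/2}\,\frac{dg}{dm}\,\mu_O\]
on $G(\bbQ_p)\times^{M(\bbQ_p)}O(\bbQ_p)$. The determinant has absolute value at most $1$.
\end{proof}

\section{Orbital integrals over the complex numbers}\label{sec:complex}

\subsection{Gaussian integrals on cones}
For a complex vector space $V$, let $\cH(V)$ be the symmetric space of positive definite Hermitian forms on $V$. Its geodesics have the form $\|X\|_t^2=\sum_je^{a_jt}|\xi_j(X)|^2$, with $(\xi_j)$ a basis of $V^*$ and $a_j\in\bbR$.

Let $O_0$ be a nilpotent orbit in a complex reductive Lie algebra $\fl$. Embed $Y=O_0\times\bbC^k$ in $V$ by a linear injection $\fl\oplus\bbC^k\to V$. Let $\nu$ be the product of the Liouville and Lebesgue measures on $Y$. It is defined by a nowhere vanishing holomorphic top form. It is a Radon measure on $V$ by \cite{Rao}, and $\nu(\tau A)=|\tau|^{2m}\nu(A)$ with $m=\frac12\dim O_0+k$. Hence the integral
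\[Z_\nu(h,X_0):=\int e^{-\|X-X_0\|_h^2}\,d\nu(X)\]
converges. We abbreviate $Z_\nu(h,0)$ to $Z_\nu(h)$, and we use the same notation for other measures.

\begin{lem}\label{lem:concave}
The function $\log Z_\nu(h)$ is concave along the geodesics of $\cH(V)$.
\end{lem}
\begin{proof}
Put $\varphi=\sum|\xi_j|^2$ and $u=\sum a_j|\xi_j|^2$, and take expectations for the probability measure proportional to $e^{-\varphi}\nu$. The second derivative of $\log Z_\nu$ at $t=0$ is
\[\mathrm{Var}(u)-\mathbb{E}\sum a_j^2|\xi_j|^2.\]

Let $P$ be the orthogonal projection of $L^2(Y,e^{-\varphi}\nu)$ onto the holomorphic functions. It commutes with the scalar action of the unit circle, so $Pu$ is invariant under the circle and hence under $\bbC^\times$. The boundary of $Y$ has codimension at least two, so $Pu$ extends to the normalization of $\overline Y$. There every $\bbC^\times$-orbit has a limit in the finite fiber over $0$. Thus $Pu$ is constant, and $Pu=\mathbb{E}u$.

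Let $Y'\subset Y$ be a dense affine open subset. It is a Stein manifold, and square integrable holomorphic functions on $Y'$ extend to $Y$. H\"ormander's estimate for top-degree forms on $Y'$ \cite[VIII, Theorem 6.1]{Dem} gives
\[\mathbb{E}|u-Pu|^2\le\mathbb{E}|\bar\partial u|^2,\]
where the norm is taken for the K\"ahler metric $i\partial\bar\partial\varphi$. This is the metric induced from $V$. The form $\bar\partial u$ is the restriction of $\sum a_j\xi_j\,d\bar\xi_j$, so $|\bar\partial u|^2\le\sum a_j^2|\xi_j|^2$.
\end{proof}

\begin{lem}\label{lem:shift}
We have $Z_\nu(h,X_0)\le C_mZ_\nu(h)$ for all $h$ and $X_0$, where $C_m$ depends only on $m$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:concave} to $Y\times\bbC\subset V\oplus\bbC$ and the geodesic $\|X-\tau X_0\|_h^2+e^r|\tau|^2$. It shows that
\[g(r)=\frac1\pi\int_\bbC Z_\nu(h,e^{-r/2}\tau X_0)\,e^{-|\tau|^2}d\tau\]
is log-concave. By dominated convergence, $g(r)\to Z_\nu(h)$ as $r\to+\infty$. A concave function with a finite limit at $+\infty$ is nondecreasing, so $g(0)\le Z_\nu(h)$. For $0<|\tau|\le1$, homogeneity gives
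\[Z_\nu(h,\tau X_0)=|\tau|^{2m}Z_\nu(|\tau|^2h,X_0)\ge|\tau|^{2m}Z_\nu(h,X_0).\]
Inserting this in the integral for $g(0)$ proves the lemma.
\end{proof}

\subsection{Symmetrization}
Let $\fg$ be complex semisimple, with a fixed Cartan subalgebra $\ft$. In this section all root subalgebras contain $\ft$. Choose a compact real form compatible with $\ft$, and let $h_0(X)=-\kappa(X,\bar X)$. Let $K_M$ be the compact form of $M$. For $h\in\cH(\fg)$ and a subspace $W\subset\fg$, put
\[v_h(W)=\det(h_0|_W)/\det(h|_W).\]
This is the normalized volume of the unit ball of $h$ in $W$. Let $\cH_R\subset\cH(\fg)$ be the set of forms for which the Lie bracket has Hilbert--Schmidt norm at most $R$. These forms are the analogues of Lie lattices.

Along a geodesic, both $\det(h|_W)$ and the squared norm of the bracket are sums of exponentials with nonnegative coefficients. Hence $\log v_h(W)$ is concave and $\cH_R$ is convex. Moreover $\log v_h(\fg)$ is affine.

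\begin{lem}\label{lem:sym}
Let $f$ be a positive, continuous, log-concave and $K_M$-invariant function on $\cH(\fg)$. For each $h\in\cH_R$ there is a $K_M$-invariant $h'\in\cH_R$ with $v_{h'}(\fg)=v_h(\fg)$ and $f(h')\ge f(h)$.
\end{lem}
\begin{proof}
The forms $h'\in\cH_R$ satisfying the last two conditions make up a nonempty closed convex set, stable under $K_M$. Apply Cartan's fixed point theorem.
\end{proof}

\begin{lem}\label{lem:maximal}
Suppose that $\fg$ is simple and that $\fm$ is maximal among its proper root subalgebras. Put $n=\dim\fn$.
\begin{enumerate}
\item The algebra $\fm$ acts faithfully on each irreducible submodule $W\subset\fn$. In particular its center has dimension at most one.
\item If $\fm=\fa'\oplus\fa''$ is a sum of ideals of dimensions $d'$ and $d''$, then $2d'd''\le n(n+d')$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The kernel $\fk$ of the action is an ideal of $\fm$, so it is stable under $\ft$ and under the Chevalley involution. The sum of $\fm$ and the centralizer of $\fk$ is therefore a root subalgebra. It contains $\fm+W$, so it equals $\fg$. Then $\fk$ is a proper ideal of $\fg$, and $\fk=0$.

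(2) Write $W=W'\otimes W''$ with $W'$ an $\fa'$-module and $W''$ an $\fa''$-module. Both are faithful by (1). Hence the multiplication map $\fa'\otimes\fa''\to\End(\fn)$ is injective. Its image consists of $\kappa$-symmetric operators, because a product of two commuting skew operators is symmetric. So $2d'd''\le n(n+1)$. This proves the claim when $d'\ge1$, and the case $d'=0$ is trivial.
\end{proof}

\subsection{The main estimate}
Let $\fm$ be a root subalgebra and $O\subset\fm$ an $M$-orbit. For an ideal $\fa$ of $\fg$, let $O_\fa$ be the projection of $O$ to $\fa$. We call $(\fm,O)$ \emph{$\ep$-balanced} if
\[\dim(\fn\cap\fa)+\dim O_\fa=2\ep\dim\fa\]
for every simple ideal $\fa\subset\fg$.

\begin{prop}\label{prop:complex}
If $(\fm,O)$ is $\ep$-balanced, then for all $h\in\cH_R$ and $X_0\in\fm$,
\[v_h(\fn)\,Z_{\mu_O}(h,X_0)\le C(d,R)\,v_h(\fg)^\ep.\]
\end{prop}
\begin{proof}
\emph{Step 1: reduction to nilpotent $O$ and $X_0=0$.} Let $\sigma+e\in O$ be a Jordan decomposition such that $\fl=\fm_\sigma$ is a standard Levi subalgebra of $\fm$. Let $\fl\oplus\fu$ be the standard parabolic subalgebra, $Q$ its group, and $O_0\subset\fl$ the orbit of $e$. Then $O=M\times^Q(\sigma+O_0+\fu)$.

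At a point of $\sigma+O_0+\fu$, the subspace $\fu$ is the radical of the symplectic form restricted to this fiber. The induced form on the quotient is that of $O_0$. The pairing between $\fu$ and the tangent space of $M/Q$ is $\pm\kappa$. None of these data depends on $\sigma$. With $\nu$ the product measure on $O_0+\fu$, we obtain
\[\mu_O=c\int_{K_M}\Ad(k)_*(\sigma+\nu)\,dk,\]
where $\sigma+\nu$ is the translate of $\nu$ and $c$ is independent of $\sigma$.

Replace $\sigma$ by $t\sigma$ and let $t\to0$. We see that $\int\Ad(k)_*\nu\,dk$ is $M$-invariant. It is carried by the induced nilpotent orbit $O'$, so it is a multiple of $\mu_{O'}$. In each simple ideal of $\fm$, the orbits $O$ and $O'$ have the same dimension \cite[Theorem 7.1.1]{CM}. Applying Lemma \ref{lem:shift} for each $k$ gives
\[Z_{\mu_O}(h,X_0)\ll Z_{\mu_{O'}}(h).\]
There are only finitely many choices of $(\fg,\fm,\fl,O_0)$ for given $d$, so the constant is uniform.

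\emph{Step 2: passage to a maximal subalgebra.} Now let $O$ be nilpotent and put $f(h)=v_h(\fn)Z_{\mu_O}(h)$. We use induction on $d$. By Lemmas \ref{lem:concave} and \ref{lem:sym} we may assume that $h$ is $K_M$-invariant. The root spaces are then mutually orthogonal for $h$, and so are the simple ideals of $\fm$.

If $\fg$ is not simple, $f(h)$ factors over the simple ideals $\fa$ of $\fg$. The claim follows by induction and Fischer's determinant inequality $\prod v_h(\fa)\le v_h(\fg)$. If $\fg$ is simple and $\fm=\fg$, then $h$ is a multiple of $h_0$ and the claim follows from \eqref{eq:homog}.

In the remaining case, choose a maximal proper root subalgebra $\fm_1\supset\fm$, with orthogonal complement $\fn_1$. Write $\fm_1=\bigoplus\fa_j$ as the sum of its center and its simple ideals. Put $n=\dim\fn_1$ and $d_j=\dim\fa_j$. Up to a constant, $f(h)$ is $v_h(\fn_1)$ times the product of the analogous functions for the pairs $\fm\cap\fa_j\subset\fa_j$. By induction,
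\[f(h)\ll f_1(h):=v_h(\fn_1)\prod_jv_h(\fa_j)^{\ep_j}.\]
Here $0\le\ep_j\le\frac12$, the exponent of the center is $0$, and
\begin{equation}\label{eq:eps}
\ep d=\frac n2+\sum_j\ep_jd_j.
\end{equation}

\emph{Step 3: a linear inequality.} It remains to show that $f_1(h)\ll v_h(\fg)^\ep$ on $\cH_R$. By Lemma \ref{lem:sym} we may assume that $h$ is $K_{M_1}$-invariant. The nonzero $\fa_j$ and the irreducible submodules $W\subset\fn_1$ are pairwise non-isomorphic irreducible $\fm_1$-modules. So they are mutually orthogonal, and $h=e^{x_j}h_0$ on $\fa_j$ and $h=e^{y_W}h_0$ on $W$. Put $y=n^{-1}\sum y_W\dim W$.

Let $W^*\subset\fn_1$ be the submodule dual to $W$. By Lemma \ref{lem:maximal}(1), $[\fa_j,W]\ne0$, and therefore $[W,W^*]$ has nonzero projection to $\fa_j$. Since $h\in\cH_R$, this gives
\[-O(1)\le x_j\le y_W+y_{W^*}+O(1).\]
Averaging over $W$ and changing the variables by bounded amounts, we may assume $0\le x_j\le2y$. It suffices to show that
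\[\Psi:=ny+\sum\ep_jd_jx_j-\ep\Bigl(ny+\sum d_jx_j\Bigr)\ge0.\]
With $\ep$ given by \eqref{eq:eps}, $\Psi$ is an affine function of $(\ep_j)$. So we may assume that every $\ep_j$ is $0$ or $\frac12$. Let $d'$ be the sum of the $d_j$ with $\ep_j=\frac12$, and let $d''$ be the sum of the others. Then $\ep=(n+d')/2d\le\frac12$ and $d=n+d'+d''$. Hence
\[\Psi\ge y\bigl(n-\ep(n+2d'')\bigr)=\frac{y}{2d}\bigl(n^2+nd'-2d'd''\bigr),\]
which is nonnegative by Lemma \ref{lem:maximal}(2).
\end{proof}

\section{Transfer from the complex numbers to $p$-adic fields}\label{sec:transfer}

Let $\pi:Y\to S$ be a morphism of reduced separated $\bbQ$-schemes of finite type, with fibers of dimension at most $n$. Let $\omega$ be a regular $n$-form on $Y$ and let $z_1,\dots,z_k$ be regular functions on $Y$. Let $\Delta$ be an invertible function on $S$ and let $\theta\in\bbQ$. For a local field $F$ of characteristic zero and $s\in S(F)$, put
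\[I_F(s,R)=|\Delta(s)|_F^{\theta}\int_{\{x\in Y_s(F)\,:\,|z_i(x)|_F\le R\ \forall i\}}|\omega|_F.\]
The integral is taken over the smooth $n$-dimensional part of the reduced fiber.

\begin{thm}\label{thm:transfer}
Suppose that $I_\bbC(\cdot,R)$ is bounded on $S(\bbC)$ for each $R$. Then there are a constant $C$ and an integer $N_0\ge1$ such that $I_F(s,1)\le C|N_0|_F^{-1}$ for every prime $p$, every finite extension $F/\bbQ_p$ and every $s\in S(F)$.
\end{thm}
\begin{proof}
\emph{Step 1: monomial charts.} By noetherian induction it suffices to take $S$ integral and to prove the bound over a dense open subset of $S$. We may cut $Y$ into locally closed pieces, and we may ignore subsets whose fibers have dimension less than $n$. So we may assume that $Y$ and $S$ are affine and integral, that $\pi$ is smooth of relative dimension $n$, that $\omega$ vanishes nowhere on the fibers, and that the $z_i$ are invertible.

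We apply weak toroidalization \cite[Theorem 1.1]{ADK} to a projective compactification of $\pi$. It gives a morphism $f:X\to B$ of smooth projective varieties, birational to $\pi$, which is toroidal for strict normal crossings divisors $D_X$ and $D_B$. Moreover $X\setminus D_X$ is an open subset of $Y$. In particular $f^*\Omega^1_B(\log D_B)$ is a subbundle of $\Omega^1_X(\log D_X)$. After shrinking $S$ we may regard it as an open subset of $B\setminus D_B$ and integrate over the fibers of $X\setminus D_X$.

We can cover $X$ by finitely many affine open sets $W$ with the following data.
\begin{itemize}
\item There are functions $x_1,\dots,x_N$ on $W$ such that the $d\log x_i$ form a basis of $\Omega^1_W(\log D_X)$. The functions $x_1,\dots,x_a$ define the components of $D_X\cap W$ and have a common zero. The other $x_i$ are units.
\item The set $W$ maps into a chart of the same kind on $B$, with functions $y_1,\dots,y_b$.
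\item There is a set $I$ of $n$ indices such that the $d\log y_j$ and the $d\log x_i$ with $i\in I$ form a basis of $\Omega^1_W(\log D_X)$.
\end{itemize}
Each of $y_j$, $z_i$, $\Delta$ and the fiberwise ratio $\omega/d\log x_I$ is a unit times a Laurent monomial in $x_1,\dots,x_a$. The exponents define linear forms $A_j$, $\zeta_i$, $\delta$ and $\lambda$ on $\bbR^a$, respectively. Put
\[A=(A_j),\qquad\ell=\lambda+\theta\delta,\qquad\sigma=\{v\in\bbR_{\ge0}^a\mid\zeta_i(v)\ge0\ \forall i\}.\]

\emph{Step 2: consequences of the complex bound.} Fix a complex point of $W$ at which $x_1,\dots,x_a$ vanish. The $x_i$ are analytic coordinates near it. Fix a small $\rho>0$. For $v\in\sigma$, let $T(v)$ be the region near this point where $\frac12\rho e^{-v_i}\le|x_i|\le\rho e^{-v_i}$ for $i\le a$ and the other coordinates range over fixed small discs. On $T(v)$ the $z_i$ are bounded independently of $v$, we have $|y_j|\asymp e^{-A_j(v)}$, and
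\[\int_{T(v)}|\Delta|_\bbC^\theta\,|\omega\wedge d\log y|_\bbC\asymp e^{-2\ell(v)}.\]
The map $y$ is \'etale and so has fibers of bounded size. Hence any region of the chart on $B$ in which each $|y_j|$ is prescribed up to a bounded factor has bounded measure for $|d\log y|_\bbC$. Fubini's theorem and the hypothesis now give
\[\sum_{v\in\mathcal V}e^{-2\ell(v)}\ll1\]
for every subset $\mathcal V\subset\sigma$ on which $A$ is constant and which is $1$-separated for the sup norm.

Taking $\mathcal V=\{tv\}$ with $t\to\infty$ shows that $\ell\ge0$ on $\sigma$. Suppose that $v,v'\in\sigma$ satisfy $Av=Av'$ and $\ell(v)=\ell(v')=0$. Taking $\mathcal V$ on the segment $[tv,tv']$ shows that $v=v'$. It follows that
\begin{equation}\label{eq:poly}
\|v-v'\|\ll\ell(v)+\ell(v')+\|Av-Av'\|\qquad(v,v'\in\sigma).
\end{equation}
Indeed, subdivide $\sigma\times\sigma$ into polyhedral cones on which both sides are linear, and compare the two sides on generators.

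\emph{Step 3: the $p$-adic bound.} Fix generators of the coordinate ring of each $W$. Since $X$ is projective, the Nullstellensatz provides an integer $N_1\ge1$ with the following property. For every $F$, each point of $X(F)$ lies in a chart $W$ whose generators have valuation at least $-\val(N_1)$ at that point. We restrict to such points of one chart. After enlarging $N_1$, all the units in Step 1 have valuation $O(c)$ there, where $c=\val(N_1)$, and $\val x_i\ge-O(c)$.

Fix $s$. For a point of the domain of integration, put $v=(\val x_1,\dots,\val x_a)$. This vector satisfies the inequalities defining $\sigma$ up to $O(c)$, so it lies within $O(c)$ of $\sigma$. Also $Av=\val y(s)+O(c)$. Thus $\ell(v)\ge-O(c)$. By \eqref{eq:poly}, for $t\ge0$ there are $O((1+c+t)^a)$ possible vectors $v$ with $\ell(v)\le t$.

The map $(y,x_I)$ is \'etale on $W\setminus D_X$, so its fibers have bounded size. Hence the part of the fiber over $s$ on which all the $\val x_i$ are prescribed has bounded measure for $|d\log x_I|_F$. We conclude that the chart contributes
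\[\ll q^{O(c)}(1+c)^N\sum_{t\ge0}(2+c+t)^aq^{-t}\ll q^{O(c)}\]
to $I_F(s,1)$. As $q^c=|N_1|_F^{-1}$, we may take for $N_0$ a power of $N_1$.
\end{proof}

\section{Orbital integrals for the Lie algebras}\label{sec:Lie}

\subsection{Finishing the proof in the Lie algebra case}
We prove a stronger statement, which is needed for the groups.

\begin{prop}\label{prop:padic}
For each $d$ there are $C$ and $N_0$ with the following property. Let $\fg$ be a simple Lie algebra of dimension $d$ over a $p$-adic field $F$, and let $\fm$ be a root subalgebra. Let $L$ be a Lie lattice with $L=L_\fm\oplus L_\fn$. For the $M$-orbit $O$ of any element of $\fm$, and any $X_0\in\fm$,
\[\vol(L_\fn)\,\mu_O(X_0+L_\fm)\le C|N_0|_F^{-1}\vol(L)^\ep,\qquad\ep=\frac{\dim\fn+\dim O}{2d}.\]
\end{prop}
\begin{proof}
Fix $\dim\fm$ and $\dim O$, and write $\bbA^d=\fm\oplus\fn$ as a sum of coordinate subspaces. Let $S$ be the set of triples $(\beta,X,X_0)$ with the following properties:
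\begin{itemize}
\item $\beta$ is a semisimple Lie bracket on $\bbA^d$, for which $\fm$ is a root subalgebra with orthogonal complement $\fn$;
\item $X,X_0\in\fm$, and the orbit of $X$ has the given dimension and is $\ep$-balanced.
\end{itemize}
Let $Y\subset S\times\fm$ be the set of $(\beta,X,X_0,X')$ such that some automorphism of $\beta$ preserving $\fm$ takes $X$ to $X'$. These conditions are first order over algebraically closed fields, so $S$ and $Y$ are constructible over $\bbQ$. Each fiber of $Y\to S$ is a union of boundedly many $\ep$-balanced orbits.

Let $\xi_i=\kappa(e_i,X')$, where $e_i$ runs through the basis of $\fm$. For a set $I$ of $\dim O$ indices, let $\mathrm{Pf}_I$ be the Pfaffian of $(\kappa(X',[e_i,e_j]))_{i,j\in I}$. The loci $\mathrm{Pf}_I\ne0$ cover $Y$, and on each of them the Liouville measure is $|d\xi_I/\mathrm{Pf}_I|$. We apply Theorem \ref{thm:transfer} to locally closed pieces of these loci. For the $z_i$ we take the structure constants of $\beta$ and the coordinates of $X'-X_0$. We choose $\Delta$ and $\theta$ so that
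\[|\Delta|^\theta=|\det(\kappa|_\fn)|^{1/2}\,|\det\kappa|^{-\ep/2}.\]
Over $\bbC$ this factor is $v_h(\fn)v_h(\fg)^{-\ep}$, where $h$ is the standard Hermitian form on $\bbC^d$. So the hypothesis of Theorem \ref{thm:transfer} holds by Proposition \ref{prop:complex}.

Now let $(\fg,\fm,O,L)$ be as in the statement. The Galois group permutes the simple ideals of $\fg\otimes\overline F$ transitively, so $(\fm,O)$ is $\ep$-balanced. Bases of $L_\fm$ and $L_\fn$ therefore give a point of $S(F)$, and its structure constants are integral. Theorem \ref{thm:transfer} at this point is the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lie}]
By \eqref{eq:homog}, the inequality is unchanged when $\ga$, $X_0$ and $L$ are multiplied by the same scalar. So we may assume that $L$ is a Lie lattice, and take $\fm=\fg$ in Proposition \ref{prop:padic}.
\end{proof}

\subsection{Dimension of affine Springer fibers}
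\begin{proof}[Proof of Corollary \ref{cor:dim}]
Let $Z\subset X_{\cG,\ga}$ be a closed subspace perfectly of finite type over $\bbF_q$. We count its points over $\bbF_{Q}$, where $Q=q^r$, with constants independent of $r$. Let $F_r/F$ be the unramified extension of degree $r$, with ring of integers $\cO_r$. Put $U=\cG(\cO_r)$ and $L=\Lie\cG\otimes\cO_r$. By Lang's theorem, $Z(\bbF_Q)\subset G(F_r)/U$. We have $\vol(U)\asymp\vol(L)=Q^{-w(\cG)}$.

Let $T=G_\ga(F_r)$ and let $T^0$ be its parahoric subgroup. The form $\kappa$ is integral on cocharacters. So the theorem of Chai and Yu \cite{CY}, used as in \cite[\S3.4]{Chi}, shows that the discriminant of $\kappa$ on the Lie algebra of the N\'eron model of $G_\ga$ has valuation at least $\mathrm{Art}_\ga$. Thus $\vol(T^0)\ll Q^{-\mathrm{Art}_\ga/2}$.

Since $Z$ is bounded, each $T$-orbit meets $Z(\bbF_Q)$ within boundedly many $T^0$-orbits. Therefore
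\[|Z(\bbF_Q)|\ll\sum_{g\in T\backslash X_{\cG,\ga}(\bbF_Q)}\frac{\vol(T^0)}{\vol(T\cap gUg^{-1})}\le\frac{\vol(T^0)}{\vol(U)}\,Q^{d_\fg(\ga)/2}\mu_\ga(L).\]
We conclude by Theorem \ref{thm:Lie} over $F_r$ and the Lang--Weil estimate.
\end{proof}

\section{Orbital integrals for the groups}\label{sec:group}

The map from $G$ to its adjoint group has degree bounded in terms of $d$, and it preserves all our measures locally. It sends a hyperspecial subgroup into a hyperspecial subgroup. So in proving Theorem \ref{thm:group} we may assume that $G$ is adjoint, and we view it inside $\mathrm{GL}(\fg)$.

\subsection{The case of a fixed prime}\label{sec:fixed}
In this subsection constants may depend on $G$ and $K$. Fix a small $K$-stable Lie lattice $\La$ such that $K_0=\exp\La$ is a uniform open subgroup of $K$.

\begin{lem}\label{lem:local}
There is an integer $c\ge0$ such that
\[\mu_\ga(\ga_1\exp(p^cL))\ll\vol(L)^{\ep(\ga)}\]
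for all $\ga\in G(\bbQ_p)$, all $\ga_1\in K$ and all $\ga_1$-stable Lie lattices $L\subset\La$.
\end{lem}
\begin{proof}
By compactness it suffices to treat $\ga_1$ near a given element of $K$. Write the Jordan decomposition of that element as $s\exp X_*$, with $X_*\in\fm=\fg_s$ nilpotent. Choose $r\ge3$ larger than the valuations of the eigenvalues of $s-1$ on $\fn$. Choose a lattice $\La'\subset\fg$ with $[X_*,\La']\subset p^r\La'$, and put
\[\fm_0=\{X\in\fm\mid[X,\La']\subset p^r\La'\}.\]
The map $(k,X)\mapsto ks\exp(X)k^{-1}$ is a submersion on $K\times\fm_0$. After conjugating by $K$ we may therefore assume that $\ga_1=s\exp X_1$ with $X_1\in\fm_0$. The integers $b,c_1,c_2$ below will be independent of $X_1$ and $L$.

The characteristic polynomials of $\ga_1$ on $\fm$ and on $\fn$ are integral, and their resultant has bounded valuation. So does $\det(\ga_1-1\mid\fn)$. Since $\ga_1$ preserves $L$, there is a $b$ with
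\begin{equation}\label{eq:split}
p^bL\subset L_\fm\oplus L_\fn,\qquad p^bL_\fn\subset(\ga_1^{-1}-1)L_\fn.
\end{equation}
In particular $p^b(L_\fm\oplus L_\fn)$ is a Lie lattice.

The operator $T=p^{-3}(\ga_1-1)|_\fm$ has integral eigenvalues, and $p^3T$ preserves $L_\fm$. By Cayley--Hamilton, $\bbZ_p[T]L_\fm\subset p^{-3d}L_\fm$. On $\fm$ we have $\ad X_1=\log(1+p^3T)$. So for large enough $c_1$ the lattice $L'=p^{c_1}\bbZ_p[T]L_\fm$ satisfies
\[L'\subset\fm_0\cap p^bL_\fm,\qquad[L',L']\subset p^2L',\qquad[X_1,L']\subset p^2L'.\]
The Campbell--Hausdorff formula then gives $\ga_1\exp L'\subset s\exp(X_1+L')$.

Next consider the map
\[(Y,Z)\longmapsto\log\bigl(\exp(\Ad(\ga_1)^{-1}Y)\exp(Z)\exp(-Y)\bigr)\]
on $p^{c_2}L_\fn\times p^{c_2}L_\fm$. Its linear part is $(\ga_1^{-1}-1)Y+Z$. For the norm defined by $L$, the inverse of the linear part is bounded by \eqref{eq:split}, and the remaining terms are Lipschitz with constant $O(p^{-c_2})$. For large enough $c_2\ge c_1$, Hensel's lemma shows that the image contains $p^cL$, where $c=c_2+2b$. Hence
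\[\ga_1\exp(p^cL)\subset\bigl\{e^Ys\exp(X)e^{-Y}\bigm|Y\in p^{c_2}L_\fn,\ X\in X_1+L'\bigr\}.\]

For large $c_2$, the exponential map from $p^{c_2}\La_\fn$ to $G/M$ is injective and preserves measure. By Lemma \ref{lem:descent},
\[\mu_\ga(\ga_1\exp(p^cL))\ll\vol(p^bL_\fn)\sum_O\mu_O(X_1+p^bL_\fm).\]
Now apply Proposition \ref{prop:padic} to $p^b(L_\fm\oplus L_\fn)$.
\end{proof}

Let $U$ and $\ga_0$ be as in Theorem \ref{thm:group}. By \cite[Theorems 3.10 and 4.5]{DDMS}, $U\cap K_0$ has a characteristic uniform subgroup of bounded index. This subgroup is $\exp L$ for a Lie lattice $L\subset\La$, and every element of $\ga_0U$ preserves $L$. The set $\ga_0U$ is a union of boundedly many cosets of $\exp(p^cL)$, and $\vol(L)\le\vol(U)$. So Lemma \ref{lem:local} proves the first assertion of Theorem \ref{thm:group}.

\subsection{Open subgroups in large residue characteristic}
Now let $K$ be hyperspecial. For given $p$ and $d$ there are finitely many pairs $(G,K)$ up to isomorphism. By \S\ref{sec:fixed} we may therefore assume that $p$ is large in terms of $d$. For the rest of this section, all constants depend only on $d$.

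Write $K=G(\bbZ_p)$ for a semisimple model of $G$, with Lie algebra $\La$. The form $\kappa$ is perfect on $\La$. A bar denotes reduction modulo $p$, and $K_1$ is the kernel of reduction. Each $\ga\in K$ has a topological Jordan decomposition $\ga=su$, in which $s$ has finite order prime to $p$ and $u$ is topologically unipotent. Both factors are limits of powers of $\ga$. The logarithm identifies the topologically unipotent elements of $K$ with the topologically nilpotent elements of $\La$, and the latter are small.

Fix an open subgroup $U\subset K$, with normalizer $N$ in $K$. Let $U^+$ be the subgroup generated by the topologically unipotent elements of $U$, and let $L$ be the $\bbZ_p$-span of their logarithms. Let $H$ be the algebraic $\bbF_p$-group generated by the one-parameter groups $\exp(t\log u)$, where $u$ runs through the unipotent elements of $\bar U$. We quote two results, valid for large $p$.

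\begin{thm}[Nori, Finis--Lapid]\label{thm:Nori}
\leavevmode
\begin{enumerate}
\item \cite[Theorems A and B, \S3]{No} The Lie algebra of $H$ is $\bar L$, and $\bar U^+$ has bounded index in $H(\bbF_p)$. Over $\overline{\bbF}_p$, the group $H$ is generated by the exponentials of the nilpotent elements of its Lie algebra.
\item \cite[\S4]{FL} $L$ is a Lie lattice, and $U^+$ is generated by the exponentials of the topologically nilpotent elements of $L$.
\end{enumerate}
\end{thm}

It follows that
\begin{equation}\label{eq:Nori}
U\cap K_1=\exp(L\cap p\La),\qquad\vol(U)\asymp[U:U^+]\vol(L).
\end{equation}

Let $P$ be a Sylow pro-$p$ subgroup of $U$. By Schur--Zassenhaus, $N_U(P)=P\rtimes D$ for a finite group $D$ of order prime to $p$, unique up to conjugation by $P$. The Frattini argument, applied to $P$ and then to $D$, gives
\begin{equation}\label{eq:Frattini}
U=U^+D,\qquad N=U^+N_N(D).
\end{equation}

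\begin{lem}\label{lem:coset}
\leavevmode
\begin{enumerate}
\item If $Z\in\fg$ and $[Z,L]\subset L$, then $U^+$ preserves $Z+L$.
\item If $u\in N$ and $u'\in uU$ are topologically unipotent, then $\log u'\in\log u+L$.
\end{enumerate}
\end{lem}
\begin{proof}
A pro-$p$ subgroup of $N$ preserves full flags in $L/pL$ and in $\La/p\La$. As $p$ is large, the logarithms of its elements preserve $L$ and $\La$ and are strictly triangular for these flags.

(1) Let $Y$ be the logarithm of a topologically unipotent element of $U$. Then $[Y,Z]\in L$ and $(\ad Y)^dL\subset pL$. So $e^{\ad Y}Z-Z\in L$.

(2) By \eqref{eq:Frattini}, $u$ is congruent modulo $U^+$ to a topologically unipotent element $\delta$ normalizing $D$. Consider the linear span of $D$ in $\End(\fg)$. On it, conjugation by $\delta$ and the left translations by $D$ generate a finite linear group of degree at most $d^2$ in characteristic zero. By Jordan's theorem its Sylow $p$-subgroup is normal, so $\delta$ centralizes $D$. Thus $u$ centralizes the group $U/U^+$, whose order is prime to $p$. It follows that $u'\in uU^+$.

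Let $P'$ be a Sylow pro-$p$ subgroup of $\langle u\rangle U^+$ containing $u$. Then $u'$ is conjugate under $U^+$ to $uv$ for some $v\in P'\cap U^+$. By (1) we may assume that $u'=uv$. A commutator of length $k\ge2$ in $\log u$ and $\log v$ lies in $p^{\lfloor(k-1)/d\rfloor}L$. So the Campbell--Hausdorff series converges and gives $\log(uv)\in\log u+L$.
\end{proof}

\begin{lem}\label{lem:count}
Let $H'\subset\mathrm{GL}_d$ be a smooth $\bbF_p$-subgroup of bounded degree, normalized by $x\in\mathrm{GL}_d(\bbF_p)$. Let $\mathcal C$ be a semisimple conjugacy class of $\mathrm{GL}_d$. The number of $y\in(xH'\cap\mathcal C)(\bbF_p)$ with $\dim(\Ad y-1)\Lie H'\le i$ is $O(p^i)$.
\end{lem}
\begin{proof}
These elements are the rational points of a variety of bounded degree. After translation, its tangent space at $y$ lies in $\Lie H'\cap(\Ad y-1)\mathfrak{gl}_d$. Since $y$ is semisimple and normalizes $H'$, this space equals $(\Ad y-1)\Lie H'$. So the variety has dimension at most $i$.
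\end{proof}

\subsection{Finishing the proof in the group case}
Let $\ga_0=s_0u_0\in N$. If $su\in\ga_0U$, then $s\in s_0U$ and $u\in u_0U$. Let $\Sigma$ be the set of reductions $\bar s$, as $su$ runs through $\ga^G\cap\ga_0U$. It lies in one semisimple class of $\mathrm{GL}_d$.

\emph{Step 1: descent.} For each element of $\Sigma$ choose $s_1u_1\in\ga^G\cap\ga_0U$ giving rise to it. Put
\[\fm=\fg_{s_1},\qquad X_1=\log u_1,\qquad j(\bar s_1)=\dim(\bar s_1-1)\bar L.\]
Since $s_1$ has order prime to $p$, we have $L=L_\fm\oplus L_\fn$.

Let $su\in\ga^G\cap\ga_0U$ with $\bar s=\bar s_1$. Then $s\in s_1(U\cap K_1)$. By Schur--Zassenhaus we may conjugate by $U\cap K_1$ so that $s=s_1$. Then $\log u\in X_1+L_\fm$ by Lemma \ref{lem:coset}(2).

We apply Lemma \ref{lem:descent} with $\Xi=U\cap K_1$, taking for $\omega$ the set of topologically nilpotent elements of $X_1+L_\fm$. This set is preserved by $\Xi\cap M$, by Lemma \ref{lem:coset}(1). By \eqref{eq:Nori},
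\[\vol(\Xi M/M)=\vol(L_\fn\cap p\La)=p^{-j(\bar s_1)}\vol(L_\fn).\]
Hence
\begin{equation}\label{eq:sum}
\mu_\ga(\ga_0U)\le\sum_{\bar s_1\in\Sigma}p^{-j(\bar s_1)}\sum_O\vol(L_\fn)\,\mu_O(X_1+L_\fm).
\end{equation}

\emph{Step 2: enlarging the lattice.} The lattice $L$ does not account for the factor $[U:U^+]$ in \eqref{eq:Nori}. We enlarge it by part of the Lie algebra of a torus.

By Jordan's theorem, $D$ has a characteristic abelian subgroup $A$ of bounded index. Let $\mathcal E\subset\End(\La)$ be the \'etale $\bbZ_p$-algebra generated by $A$. Over an unramified extension, $\La$ is the sum of the weight spaces $\La_\chi$ of $A$. A unit $(t_\chi)$ of $\mathcal E$ is a Lie algebra automorphism exactly when $t_\chi t_\psi=t_{\chi\psi}$ for all $\chi,\psi$ with $[\La_\chi,\La_\psi]\ne0$. There are boundedly many such systems of equations. So they define a group with boundedly many components, whose identity component is a torus $S\subset G$ of bounded degree.

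The group $A_0=A\cap S(\bbZ_p)$ has bounded index in $D$, and $N_N(D)$ normalizes $S$. The Lie algebra $\fs\subset\La$ of $S$ acts through $\mathcal E$, so $[\fs,L]\subset L$.

By \eqref{eq:Frattini}, $s_0U$ is a union of boundedly many sets $\delta A_0U^+$, where $\delta\in N_N(D)$ has finite order prime to $p$. Fix one of them, and let $\Sigma_\delta$ be the set of $\bar s_1\in\Sigma$ with $s_1\in\delta A_0U^+$. Put
\[\tilde L=L+(\delta-1)\fs,\qquad p^k=[\tilde L:L].\]
Since $\fs$ is abelian and normalizes $L$, this is a Lie lattice.

By Lemma \ref{lem:coset}(1), $A_0U^+$ acts trivially on $(L+\fs)/L$, so each $s_1$ acts there as $\delta$. Thus $s_1$ preserves $\tilde L$ and has no nonzero fixed vector in $\tilde L/L$. It follows that $\tilde L=L_\fm\oplus\tilde L_\fn$ and $\vol(\tilde L_\fn)=p^k\vol(L_\fn)$. Write $\ep=\ep(\ga)$. Proposition \ref{prop:padic} for $\tilde L$ gives
\begin{equation}\label{eq:term}
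\vol(L_\fn)\,\mu_O(X_1+L_\fm)\ll p^{-k(1-\ep)}\vol(L)^\ep.
\end{equation}

\emph{Step 3: counting.} We claim that
\begin{equation}\label{eq:count}
\sum_{\bar s_1\in\Sigma_\delta}p^{-j(\bar s_1)}\ll\min\bigl([U:U^+],\,p^k\bigr).
\end{equation}
The group $H$ is a product of boundedly many one-parameter groups, so it is defined by equations of bounded degree. Applying Lemma \ref{lem:count} with $H'=H$ to each coset of $U^+$ in $s_0U$ gives the first bound.

The torus $\bar S$ preserves $\bar L$, so it normalizes $H$ by Theorem \ref{thm:Nori}(1). Put $H'=\bar SH$. The group scheme $\bar S\cap H$ is defined by equations of bounded degree. By Cartier's theorem and spreading out, it is smooth for large $p$. Hence $\Lie H'=\bar\fs+\bar L$. For $\bar s_1\in\Sigma_\delta$, the space $(\bar s_1-1)(\Lie H'/\bar L)$ is a quotient of $\tilde L/L$. So
\[\dim(\bar s_1-1)\Lie H'\le j(\bar s_1)+k.\]
Lemma \ref{lem:count} for the coset $\bar\delta H'$ now gives the second bound.

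The right side of \eqref{eq:count} is at most $[U:U^+]^\ep p^{k(1-\ep)}$. Combining this with \eqref{eq:sum}, \eqref{eq:term} and \eqref{eq:Nori}, we obtain
\[\mu_\ga(\ga_0U)\ll\bigl([U:U^+]\vol(L)\bigr)^\ep\ll\vol(U)^\ep.\]
This completes the proof of Theorem \ref{thm:group}. \qed

\section{Congruence subgroups}\label{sec:global}

\subsection{Fixed points}
Let $G$ and $K$ be as in Theorem \ref{thm:group}, and let $\La\subset\fg$ be a $K$-stable lattice. For $\ga\in K$, let $\ga^K$ be its conjugacy class in $K$, and let $t(\ga)$ be the order of the torsion subgroup of $\La/(\Ad\ga-1)\La$.

\begin{lem}\label{lem:prob}
Let $\ga\in K$, and let $U$ and $\ga_0$ be as in Theorem \ref{thm:group}. For Haar-random $k\in K$, the probability that $k\ga k^{-1}\in\ga_0U$ is at most
\[C\,t(\ga)^{1/2}[K:U]^{-\ep(\ga)}.\]
Here $C$ depends only on $(G,K,\La)$. It depends only on $d$ if $K$ is hyperspecial, $\La$ is the Lie algebra of the corresponding model, and $p$ is large.
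\end{lem}
\begin{proof}
The probability is at most $\mu_\ga(\ga_0U)/\mu_\ga(\ga^K)$. So it suffices to show that $\mu_\ga(\ga^K)\gg t(\ga)^{-1/2}$.

Put $\La_\ga=\La\cap\fg_\ga$. The map $1-\Ad\ga$ embeds $\La/\La_\ga$ in $\La\cap\fg_\ga^\perp$ with index $t(\ga)$. These two lattices are dual under $\kappa$ up to bounded index. Therefore
\[\mu_\ga(\ga^K)\asymp t(\ga)^{-1/2}\,\frac{\vol(K)}{\vol_{\La_\ga}(K\cap G_\ga)},\]
where the measure on $G_\ga$ is normalized by $\La_\ga$.

The image of $G_\ga$ in $\End(\La)$ is a smooth variety of bounded degree. Up to a bounded factor, the measure on its points in $\mathrm{GL}(\La)$ is the maximum of the measures $|dx_I|$, taken over coordinate projections of the same dimension. Each of these has total mass at most the degree. So the denominator is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
By strong approximation, $\Gamma/\Delta=K/U$. So the ratio to be bounded is the probability that $k\ga k^{-1}\in U$ for random $k\in K$.

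The group $U$ is the preimage of a subgroup of a finite product $K_{v_1}\times\dots\times K_{v_r}$. Let $U_i$ be the image in $K_{v_i}$ of the subgroup of elements of $U$ that are trivial at $v_1,\dots,v_{i-1}$. It is normal in the image of $U$ in $K_{v_i}$, and
\[[K:U]=\prod_i[K_{v_i}:U_i].\]
Once the first $i-1$ components of an element of $U$ are given, its $i$-th component is confined to one coset of $U_i$ in that image.

We choose the components of $k$ one after another, and apply Lemma \ref{lem:prob} to $\mathrm{Res}_{E_{v_i}/\bbQ_p}G$ whenever $U_i\ne K_{v_i}$. Since $t(\ga)$ is the product of its local analogues, the probability is at most
\[C^{r'}t(\ga)^{1/2}[K:U]^{-\ep(\ga)},\]
where $r'$ is the number of indices with $U_i\ne K_{v_i}$.

As $G$ is simply connected, almost every $K_v$ is generated by its pro-$p$ subgroups, where $p$ is the residue characteristic of $v$. A proper open subgroup of such a $K_v$ has index at least $p$. Hence $C^{r'}\ll_\eta[K:U]^\eta$.
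\end{proof}

\begin{ex}\label{ex:sharp}
Let $G$ be a simply connected simple Chevalley group and $K=G(\bbZ_p)$. Let $\theta$ be the highest root and $\ga=x_\theta(1)$. The class of $\ga$ has dimension $2(h^\vee-1)$, where $h^\vee$ is the dual Coxeter number. Write $K(p^m)$ for the principal congruence subgroups. Put $a=\theta^\vee(p^n)$ and $U=a^{-1}K(p^{2n})a$. Since $\langle\alpha,\theta^\vee\rangle\le2$ for all roots $\alpha$, we have $U\subset K$, with index $\asymp p^{2nd}$.

Consider the elements $a^{-1}kx_\theta(p^{2n})k^{-1}a$ with $k\in K(p)$. They lie in $U$. Write $k=bu$, with $b$ in the negative Borel subgroup and $u$ in the positive unipotent subgroup. Then $u$ commutes with $x_\theta$ and $a^{-1}ba\in K$, so these elements also lie in $\ga^K$. By invariance and \eqref{eq:homog}, they form a set of measure $\asymp p^{-2n(h^\vee-1)}$. Hence $\Gamma=G(\bbZ)$ and $\Delta=\Gamma\cap U$ satisfy
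\[\Fix(\ga,\Gamma/\Delta)\gg[\Gamma:\Delta]^{1-\ep(\ga)}\qquad(n\to\infty).\]
\end{ex}

In $\mathrm{SL}_n$, every noncentral class has dimension at least $2(n-1)$, with equality for transvections. This gives the exponent $1/(n+1)$ stated in the introduction.

\subsection{The trace formula}
Keep the notation of Theorem \ref{thm:global}, and assume that $\Gamma$ is cocompact in $G_\infty=G(E\otimes\bbR)$. Let $\ep_0$ be the minimum of $\ep(\ga)$ over the noncentral $\ga\in\Gamma$.

\begin{cor}\label{cor:trace}
For $f\in C_c^\infty(G_\infty)$, $\eta>0$ and every congruence subgroup $\Delta\subset\Gamma$,
\[\frac{\mathrm{tr}\bigl(f\mid L^2(\Delta\backslash G_\infty)\bigr)}{\vol(\Delta\backslash G_\infty)}=\sum_{z\in\Delta\cap Z_G}f(z)+O_{\Gamma,f,\eta}\bigl([\Gamma:\Delta]^{-\ep_0+\eta}\bigr).\]
\end{cor}
\begin{proof}
By Selberg's trace formula, the trace is the sum over the conjugacy classes of $\Gamma$ of
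\[\vol(\Gamma_\ga\backslash G_{\infty,\ga})\,O_\ga(f)\,\Fix(\ga,\Gamma/\Delta).\]
Only a finite set of classes contributes, and it is independent of $\Delta$. The central classes give the main term. Apply Theorem \ref{thm:global} to the others.
\end{proof}

\end{document}
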